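\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[K\"ahler--Einstein metrics on polygon spaces]{Duistermaat--Heckman measures and K\"ahler--Einstein metrics on moduli spaces of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of equilateral $n$-gons in $\R^3$ is K-stable, and hence carries a K\"ahler--Einstein metric, for every $n\geq5$. The same holds for polygons in any compact semisimple Lie algebra whose sides lie in the orbit of the Weyl vector. The main step is a general theorem: every anticanonical reduction of a complete flag manifold that is free in codimension one is K-semistable. This follows from an inequality between the Duistermaat--Heckman measure of a divisorial valuation and its mirror image, which we obtain from the Steinberg module by reduction modulo $p$. We then determine all smooth polygon spaces $M(r)$ that admit a K\"ahler--Einstein metric. By a separate argument we find such metrics on the spaces of spherical polygons with an odd number of sides of length $\pi/2$.
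\end{abstract}

\maketitle

\section{Introduction}

For $r=(r_1,\dots,r_n)\in\R^n_+$, the polygon space $M(r)$ parametrizes $n$-tuples of vectors in $\R^3$ with lengths $r_i$ and sum zero, up to rotation. It is the symplectic reduction of a product of spheres by $SO(3)$. Klyachko \cite{Kl} and Kapovich and Millson \cite{KM} identified it with a GIT quotient of $(\P^1)^n$ by $PGL_2$. For generic $r$ it is a projective manifold of dimension $n-3$.

Polygon spaces are the first members of a larger family. Let $X$ be the complete flag manifold of a complex semisimple group and let $H$ be a connected reductive subgroup. The \emph{anticanonical reduction}
$$X\git H=\Proj\bigoplus_{m\geq0}H^0(X,-mK_X)^H$$
is the symplectic quotient at level zero of the coadjoint orbit through the Weyl vector $\rho$. When $H$ is a maximal torus it is a weight variety. When $X=(G/B)^n$ and $H=G$ acts diagonally, it is the space
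$$M_n(G)=\{(\xi_1,\dots,\xi_n)\in\cO_\rho^{\,n}\mid \xi_1+\dots+\xi_n=0\}/G_c$$
of polygons with sides in the coadjoint orbit $\cO_\rho$ of the compact form $G_c$. For $G=PGL_2$ this is the equilateral space $M(1,\dots,1)$.

Much is known about the cohomology of these spaces. Hausmann and Knutson \cite{HK} computed the integral cohomology ring of $M(r)$, and Goldin \cite{Go} treated weight varieties. Mandini \cite{Ma} used the Duistermaat--Heckman theorem to recover $H^*(M(r),\C)$ from the symplectic volume. The K\"ahler class and its intersection numbers are thus well understood, and the next question is whether the class contains a canonical metric. On $X\git H$ the class is proportional to $c_1$ (under the mild hypothesis below), so the question is whether there is a K\"ahler--Einstein metric. By the Yau--Tian--Donaldson theorem this is a question of K-stability.

Futaki \cite{Fut} studied the problem for reductions of Fano manifolds in general. The quotient is again Fano, but it need not be K\"ahler--Einstein, even if one starts from a product of projective spaces (Section \ref{examples}). Among equilateral polygon spaces, that of pentagons is the quintic del Pezzo surface and that of hexagons is the Segre cubic. These are K\"ahler--Einstein by the results of Tian \cite{T90} and of Liu and Xu \cite{LiuXu}. We know of no earlier result for $n\geq7$. The analogous question for moduli of bundles on curves appears in the problem list of Xu and Zhuang \cite{XZ}; see also \cite{Ke}.

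Our approach uses volume functions, as \cite{Ma} does, but we need them along every divisor over the quotient. They cannot all be computed. We show that they all satisfy one inequality.

The paper is organized as follows. Section \ref{reductions} collects the facts we need on reductions that are \emph{free in codimension one}, meaning that the points of $X$ which are not stable or have nontrivial stabilizer form a set of codimension at least two. This holds for $M_n(G)$ when $n\geq5$.

In Section \ref{volume} we consider a prime divisor $E$ over such a reduction $Y$, with log discrepancy $A$, and the function $f_E(t)=\vol(-\frac12K_Y-tE)$. We prove that
\begin{equation}\label{intro}
f_E(t)+f_E(A-t)\leq f_E(0)\qquad\text{for }0\leq t\leq A.
\end{equation}
In other words, the Duistermaat--Heckman measure of $E$ lives on $[0,A]$ and lies to the left of its mirror image. Integrating gives Theorem \ref{semistable}:
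\begin{quote}
\emph{Every anticanonical reduction of a complete flag manifold that is free in codimension one is a K-semistable Fano variety.}
\end{quote}
The inequality comes from the nondegeneracy of the Frobenius trace pairing on $H^0(Y,\frac{1-p}{2}K_Y)$ modulo large primes $p$. Pande \cite{Pa} used this pairing to show that a Frobenius version of the alpha invariant is at most $1/2$, and deduced from the Steinberg module that equality holds for varieties of complete flags. The passage to quotients and the consequence \eqref{intro} are what we add.

In Section \ref{equality} we analyze equality in \eqref{intro}. For $M_n(G)$ it is incompatible with invariance under permutations of the sides. This gives Theorem \ref{stable}:
\begin{quote}
\emph{For every semisimple $G$ and every $n\geq5$, the space $M_n(G)$ is K-stable and carries a unique K\"ahler--Einstein metric in the anticanonical class.}
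\end{quote}
The bound on $n$ is sharp, since $M(1,1,1,1)=\P^1$ is not K-stable. For other subgroups $H$ we prove semistability only.

In Section \ref{classification} we return to arbitrary side lengths. For each $n\geq 5$, a smooth $M(r)$ with $r$ generic is K\"ahler--Einstein exactly when it is isomorphic to $\P^{n-3}$ or $(\P^1)^{n-3}$ or, for odd $n$, to $M(1,\dots,1,n,n)$ or $M(1,\dots,1)$ (Theorem \ref{list}). Finally, we consider polygons in $S^3$ with an odd number of sides of length $\pi/2$. Their moduli space has an $(n-3)$-dimensional family of complex structures, and all of these are K\"ahler--Einstein (Theorem \ref{spherical}).

\section{Polygon Spaces as Reductions of Flag Manifolds}\label{reductions}

Let $X$ be the complete flag manifold of an adjoint semisimple group $\widehat G$, and let $H\subset\widehat G$ be a connected reductive subgroup. We give $-K_X$ its natural linearization and write $\pi\colon X^{ss}\to Y=X\git H$ for the quotient map. Let $X^\circ$ be the open set of stable points with trivial stabilizer. Then $X^\circ\to Y^\circ=\pi(X^\circ)$ is a principal $H$-bundle over a smooth variety. The reduction is free in codimension one if $X\setminus X^\circ$ has codimension at least two. The case $H=\{1\}$, $Y=X$, is included and will be used.

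\begin{lemma}\label{basic}
If the reduction is free in codimension one, then $Y\setminus Y^\circ$ has codimension at least two in the normal variety $Y$, the divisor $-K_Y$ is $\Q$-Cartier and ample, and $H^0(Y,-mK_Y)=H^0(X,-mK_X)^H$.
\end{lemma}

\begin{proof}
A prime divisor of $Y$ is Cartier at its generic point and $\pi$ is onto. So its preimage contains a divisor of $X^{ss}$, and therefore meets $X^\circ$. As $H$ acts trivially on $\det\mathfrak h$, there is an equivariant isomorphism $\pi^*\omega_{Y^\circ}\simeq\omega_{X^\circ}$. This identifies the spaces of sections. Some $-mK_X$ descends to an ample line bundle on $Y$, which agrees with $-mK_Y$ on $Y^\circ$ and hence everywhere.
\end{proof}

Now let $G$ be a nontrivial adjoint semisimple group with Lie algebra $\g$ and flag manifold $\cB$. Take $X=\cB^n$ and $H=G$, so that $Y=M_n(G)$. Two general flags have a maximal torus as stabilizer. The roots generate its character group, so three general flags have trivial stabilizer. The estimate in the next proof is of the kind used by Belkale and Kumar \cite{BK}.

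\begin{prop}\label{generic}
Let $n\geq5$. If $(x_1,\dots,x_{n-1})\in\cB^{n-1}$ is general, then $(x_1,\dots,x_n)\in X^\circ$ for every $x_n\in\cB$.
\end{prop}

\begin{proof}
Only stability needs proof. Let $\lambda$ be a nontrivial one-parameter subgroup, $\g=\bigoplus\g_j$ its grading, and $P$ the parabolic subgroup with Lie algebra $\g_{\geq0}$. Let $\mathfrak b_a$ be the Borel subalgebra of $x_a$, and put
$$h=\sum_{j\leq0}\dim\g/\g_{\geq j}>0,\qquad h_a=\sum_{j\leq0}\dim\g/(\g_{\geq j}+\mathfrak b_a)\leq h.$$
The limit $\lim_{t\to0}\lambda(t)x_a$ lies in the $P$-orbit of $x_a$. Hence the negative weights of $\lambda$ on the tangent space at this limit add up to $-h_a$. The absolute values of all the weights add up to $h$. By the Hilbert--Mumford criterion we must show that $\sum_{a}(h-2h_a)>0$.

By Kleiman's theorem, the Schubert cells defined by general flags $x_1,\dots,x_{n-1}$ meet transversally in each of the finitely many partial flag manifolds of $G$. At the point $P$ this says that
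$$\g/\g_{\geq0}\longrightarrow\bigoplus_{a<n}\g/(\g_{\geq0}+\mathfrak b_a)$$
is onto. We need to compare weights under this map. Choose $p_a\in P$ such that $p_ax_a$ is fixed by $\lambda$. The map becomes
$$\xi\longmapsto(\mathrm{Ad}(p_a)\xi)_a\in\bigoplus_{a<n}N_a,\qquad N_a=\g/(\g_{\geq0}+\mathrm{Ad}(p_a)\mathfrak b_a),$$
with graded source and target. Since $\mathrm{Ad}(p_a)$ preserves every $\g_{\geq j}$, the map does not lower weights. It therefore induces, for each $j\leq0$, a surjection
$$\g/\g_{\geq j}\longrightarrow\bigoplus_{a<n}\g/(\g_{\geq j}+\mathfrak b_a).$$
Adding dimensions gives $\sum_{a<n}h_a\leq h$. Thus $\sum_a(h-2h_a)\geq(n-4)h>0$.
\end{proof}

\begin{prop}\label{aut}
For $n\geq5$ the reduction $M_n(G)$ is free in codimension one and has finite automorphism group.
\end{prop}

\begin{proof}
An irreducible subvariety of codimension $c<n$ in $\cB^n$ dominates the product of some $n-c$ factors. Indeed, its conormal space at a smooth point projects injectively to the cotangent spaces of some $c$ factors, and then the projection to the other factors is a submersion at that point.

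By Proposition \ref{generic} and symmetry, $X\setminus X^\circ$ dominates no product of $n-1$ factors, so it has codimension at least two. Likewise, the locus where $\g\otimes\cO_X\to T_X$ drops rank dominates no product of three factors, so it has codimension at least three. The cokernel $\mathcal Q$ of this map has projective dimension at most one, and is therefore reflexive. Since $H^0(\cB,T_\cB)=\g$ and $H^1(X,\cO_X)=0$,
$$H^0(Y^\circ,T_Y)=H^0(X^\circ,\mathcal Q)^G=H^0(X,\mathcal Q)^G=(\g^n/\g)^G=0.$$
As $-K_Y$ is ample, $\mathrm{Aut}(Y)$ is a linear algebraic group. Its Lie algebra vanishes, so it is finite.
\end{proof}

\section{The Volume Inequality}\label{volume}

\subsection{The valuative criterion}

Let $Y$ be a normal projective variety of dimension $d>0$ with $-K_Y$ ample and $\Q$-Cartier. We call $Y$ \emph{Fano} if it is also klt. Throughout we write
$$L=-\tfrac12K_Y.$$
On a complete flag manifold $L$ is the line bundle of weight $\rho$. In general we fix an even $\ell>0$ with $\ell L$ Cartier and consider $kL$ for multiples $k$ of $\ell$.

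Let $E$ be a prime divisor on a resolution $\sigma\colon\widetilde Y\to Y$. Its \emph{center} is $\sigma(E)$, and its log discrepancy is $A(E)=1+\ord_E(K_{\widetilde Y}-\sigma^*K_Y)$. For $t\geq0$ put
$$f_E(t)=\vol(\sigma^*L-tE)=\lim_{k\to\infty}\frac{d!}{k^d}\dim\{s\in H^0(Y,kL)\mid\ord_Es\geq kt\}.$$
This function is continuous and nonincreasing. The probability measure $-df_E/f_E(0)$ is the \emph{Duistermaat--Heckman measure} of $E$, see \cite{BHJ}. Twice its mean is
$$S(E)=\frac2{f_E(0)}\int_0^\infty f_E(t)\,dt.$$
The divisor $E$ is \emph{dreamy} if the algebra $\bigoplus_{k,j\geq0}H^0(\widetilde Y,k\sigma^*L-jE)$ is finitely generated. We use the following known results.

\begin{theorem}\label{known}
Let $Y$ be a Fano variety.
\begin{enumerate}
\item \textup{(\cite{Fuj,Li})} $Y$ is K-semistable if and only if $S(E)\leq A(E)$ for all $E$.
\item \textup{(\cite[Theorem 1.1]{Zh}, with \cite{LX,Fuj})} If $Y$ is K-semistable, a finite group $\Gamma$ acts on $Y$, and $S(E)<A(E)$ for all $\Gamma$-invariant dreamy $E$, then $Y$ is K-polystable.
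\item \textup{(\cite{CDS,LTW,LXZ,BBEGZ})} If $Y$ is K-polystable and $\mathrm{Aut}(Y)$ is finite, then $Y$ is K-stable and has a unique K\"ahler--Einstein metric in $c_1(Y)$.
\end{enumerate}
\end{theorem}

When $Y$ is singular, the metric is understood as in \cite{BBEGZ}: it is smooth on the regular locus and has bounded local potentials.

\subsection{The Frobenius pairing}

On a smooth variety over $\overline{\mathbb F}_p$, duality for the Frobenius morphism $F$ gives a trace map $\tr\colon F_*\omega^{1-p}\to\cO$. It commutes with restriction to open sets and satisfies $\tr(g^pu)=g\tr(u)$. For every line bundle $\mathcal M$ it induces an isomorphism
\begin{equation}\label{duality}
F_*(\omega^{1-p}\otimes\mathcal M^{-1})\simeq\mathcal Hom(F_*\mathcal M,\cO).
\end{equation}
On a normal projective variety we apply this on the smooth locus, where regular functions are constant. For odd $p$ we obtain a pairing
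$$\langle s,s'\rangle=\tr(ss')^p\in\overline{\mathbb F}_p,\qquad s,s'\in H^0((p-1)L).$$
The $p$-th power serves only to make it bilinear.

Let $Y=X\git H$ be free in codimension one. We choose models over a finitely generated subring $\Lambda\subset\C$ of the groups with their maximal tori, of $X$ and $Y$, of the principal bundle $X^\circ\to Y^\circ$ and of the line bundle $\ell L$. After inverting an element of $\Lambda$, the models are flat, and normality and the codimension conditions of Section \ref{reductions} hold on all geometric fibers. For every large prime $p$ there is a homomorphism $\Lambda\to\overline{\mathbb F}_p$. We write $Y_p$ for the resulting fiber.

\begin{prop}\label{pairing}
For all large $p$, the pairing on $H^0(Y_p,(p-1)L)$ is nondegenerate.
\end{prop}

\begin{proof}
We work over $\overline{\mathbb F}_p$, drop the subscript $p$, and use the relative Frobenius $F\colon X\to X'$. Let $St=H^0(X,(p-1)L)$ be the Steinberg module. By the theorem of Andersen and Haboush \cite{An,Ha}, the evaluation map
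$$St\otimes\cO_{X'}\longrightarrow F_*\cO_X((p-1)L)$$
is an isomorphism. It is $H$-equivariant, where $H$ acts on $X'$ through $H'=H/H_1$ and $H_1$ is the Frobenius kernel.

We take invariants in two stages, as is done for rings of invariants in \cite{SV,RSV}. Put $N=St^{H_1}$, a representation of $H'$. For open $U\subset Y^\circ$,
$$H^0(U,(p-1)L)=\big(St\otimes\cO((\pi^{-1}U)')\big)^H=\big(N\otimes\cO((\pi^{-1}U)')\big)^{H'}.$$
So $\mathcal E=F_*\cO_{Y^\circ}((p-1)L)$ is the vector bundle associated with $N$ and the principal $H'$-bundle $(X^\circ)'\to(Y^\circ)'$. Since $\cO(X^\circ)$ consists of constants, $H^0(\mathcal E)=N^{H'}$.

If $\nu$ is a weight of $N$, then $p\nu$ is a weight of $H$ on $St$. The weights of $\widehat G$ on $St$ lie in $p-1$ times the convex hull of the Weyl orbit of $\rho$. Hence $\nu$ belongs to a finite set that does not depend on $p$. For large $p$, all composition factors of $N$ thus have highest weight in the lowest alcove. Such simple modules are both Weyl modules and induced modules, so there are no extensions between them \cite[II.4.13, II.5.6]{Ja}. Therefore $N$ is semisimple.

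It follows that every nonzero $s\in N^{H'}$ spans a direct summand of $N$. Hence some map $\mathcal E\to\cO$ sends $s$ to $1$. By \eqref{duality} it has the form $\tr(s'\,\cdot\,)$ with $s'\in H^0(Y,(p-1)L)$, and $\langle s,s'\rangle\neq0$.
\end{proof}

\subsection{The Semistability Theorem}

\begin{theorem}\label{semistable}
Let $Y=X\git H$ be an anticanonical reduction of a complete flag manifold, free in codimension one. For every prime divisor $E$ over $Y$ we have $A=A(E)>0$ and
\begin{equation}\label{main}
f_E(t)+f_E(A-t)\leq f_E(0)\qquad\text{for }0\leq t\leq A.
\end{equation}
In particular, $Y$ is a K-semistable Fano variety.
\end{theorem}

\begin{proof}
Include $\sigma\colon\widetilde Y\to Y$ and $E$ among the data defined over $\Lambda$. We may assume that on every fiber $\sigma$ is a resolution and $E$ is a prime divisor of log discrepancy $A$. Let $p\equiv1\bmod\ell$ be a large prime and put $k=p-1$.

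Suppose that $s,s'\in H^0(Y_p,kL)$ satisfy $\ord_Es+\ord_Es'>kA$. We claim that $\langle s,s'\rangle=0$; the argument is the one by which F-purity implies log canonicity \cite{HW}. As a rational section of $\omega_{\widetilde Y_p}^{1-p}$, the product $ss'$ has order
$$\ord_Es+\ord_Es'-k(A-1)>p-1$$
along $E$. It is therefore divisible by the $p$-th power of a local equation of $E$. So the constant $\tr(ss')$ vanishes along $E$, which proves the claim.

Fix $t,t'\geq0$ with $t+t'>A$. The sections of order at least $kt$ are orthogonal to those of order at least $kt'$. By Proposition \ref{pairing},
$$h^0(\widetilde Y_p,k\sigma^*L-\lceil kt\rceil E)+h^0(\widetilde Y_p,k\sigma^*L-\lceil kt'\rceil E)\leq h^0(Y_p,kL).$$
By semicontinuity, each term on the left is at least the corresponding dimension over $\C$. By Serre vanishing over $\Lambda$, the right side equals $h^0(Y,kL)$ for large $p$. Letting $p\to\infty$ gives
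$$f_E(t)+f_E(t')\leq f_E(0).$$
If $A\leq0$ we could let $t,t'\to0$, which is absurd because $f_E(0)>0$. So $A>0$, the variety $Y$ is klt, and \eqref{main} follows by continuity.

Taking $t=0$ gives $f_E(A)=0$. Integrating \eqref{main} over $[0,A]$ then gives $S(E)\leq A$, and Theorem \ref{known}(1) applies.
\end{proof}

Since $f_E(A)=0$ and $L$ is ample, we also have
\begin{equation}\label{lc}
\ord_Es\leq kA(E)\qquad\text{for all }0\neq s\in H^0(Y,kL).
\end{equation}
That is, the pair $(Y,\frac1k\operatorname{div}s)$ is log canonical.

\subsection{Examples}\label{examples}

Let $Y=M(1,1,1,1,1)$ and let $E$ be the $(-1)$-curve of pentagons whose first two sides $e_1,e_2$ are equal. Then $A=1$, and
$$f_E(t)=\tfrac54-t-t^2\quad(0\leq t\leq\tfrac12),\qquad f_E(t)=2(1-t)^2\quad(\tfrac12\leq t\leq1).$$
The Duistermaat--Heckman measure of $E$ is the distribution of $1-\frac12|e_1+e_2|$ under the symplectic volume. For $t\leq\frac12$ the left side of \eqref{main} is $\frac54-t+t^2$, and $S(E)=\frac{13}{15}$.

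Next let $\widehat G$ be simple, not of type $A_1$ or $A_2$, and let $H$ be a maximal torus. Every simple root $\alpha$ has coefficient greater than $1$ in $\rho$. On the Schubert cells of codimension at most one, a nontrivial dominant one-parameter subgroup $\lambda$ has Hilbert--Mumford weight $2\langle\rho,\lambda\rangle$ or $2\langle\rho-\alpha,\lambda\rangle$, and both are positive. Also, every nontrivial element of $H$ is nontrivial on at least two positive roots, so its fixed locus has codimension at least two. Thus the weight variety $X\git H$ is free in codimension one, and it is K-semistable.

The theorem fails for partial flag manifolds. Let $\C^*$ act on $\P^2\times\P^1\times\P^1$ by scaling the affine chart $\C^4$. The anticanonical reduction is free in codimension one. It is the toric Fano variety with polytope
$$y_1,y_2\geq-1,\qquad y_1+y_2\leq1,\qquad |u_1|,|u_2|\leq1,\qquad y_1+y_2+u_1+u_2=0.$$
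The function $y=y_1+y_2$ has density proportional to $(y+2)(2-|y|)$ on $[-2,1]$, and $\int_{-2}^1y(y+2)(2-|y|)\,dy=\frac5{12}$. So the Futaki invariant is nonzero and the quotient is not K-semistable.

\section{The Case of Equality}\label{equality}

In this section we prove the following.

\begin{theorem}\label{stable}
For every nontrivial adjoint semisimple group $G$ and every $n\geq5$, the Fano variety $M_n(G)$ is K-stable. It has a unique K\"ahler--Einstein metric in its anticanonical class.
\end{theorem}

A \emph{divisorial valuation} is a positive rational multiple $v=b\ord_E$, and $A(v)=bA(E)$. The trivial valuation has $A=0$. The restriction of a divisorial valuation along a dominant map is divisorial or trivial \cite[Lemma 4.1]{BHJ}. We shall study the sections that attain the bound \eqref{lc}:
$$W_k(v)=\{s\in H^0(kL)\mid v(s)\geq kA(v)\}.$$
Let $\kappa(v)$ be the largest dimension of the image of the rational map defined by some $W_k(v)$, $k>0$. We put $\kappa(v)=-\infty$ if all these spaces vanish.

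\subsection{The two ends of the Duistermaat--Heckman measure}

\begin{lemma}\label{ends}
Let $Y$ be as in Theorem \ref{semistable}, of dimension $d$, and let $v=\ord_E$ have center $Z$ of codimension $c$. Then $\kappa(v)\leq d-c$. If $E$ is dreamy and $S(E)=A(E)$, then $\kappa(v)=d-c$.
\end{lemma}

\begin{proof}
Suppose that a nonempty subscheme of codimension $c>0$ is blown up in a $d$-dimensional variety with ample class $L$, and let $D$ be the exceptional divisor. Then $L^{d-i}D^i=0$ for $0<i<c$, while $L^{d-c}D(-D)^{c-1}>0$ because $-D$ is relatively ample. Hence
\begin{equation}\label{blowup}
L^d-(L-tD)^d\asymp t^c\qquad\text{as }t\to0^+.
\end{equation}

Blow up $Z\subset Y$. For small $t$ the class $L-tD$ is ample and $f_E(t)\geq(L-tD)^d$. By \eqref{main} and \eqref{blowup}, $f_E(A-t)=O(t^c)$. If $\kappa=\kappa(v)\geq0$, then on a suitable resolution $\sigma^*L-AE$ is the sum of an effective class and a semiample class $M$ of Iitaka dimension $\kappa$. For small $\tau>0$ this gives
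$$f_E((1-\tau)A)\geq(\tau\sigma^*L+(1-\tau)M)^d\geq C\tau^{d-\kappa}$$
with $C>0$. Thus $d-\kappa\geq c$.

Now let $E$ be dreamy with $S(E)=A$. By continuity, \eqref{main} is then an equality for all $t$. The associated graded ring $R=\bigoplus_{k,j}\mathrm{gr}_v^jH^0(Y,kL)$ is a finitely generated domain. After enlarging $\ell$, it is generated in degree $k=\ell$. Let $\mathfrak a$ be the ideal spanned by the elements of positive weight $j$. If $C'$ bounds the weights of the generators, then
$$\mathfrak a^j\subset R_{\geq j}\subset\mathfrak a^{\lceil j/C'\rceil}.$$
Apply \eqref{blowup} to the blow-up of $\mathfrak a$ in $\Proj R$. It shows that the asymptotic proportion of $R_k$ of weight less than $kt$ is comparable to $t^{d-e}$, where $e=\dim\Proj(R/\mathfrak a)$. Here $R/\mathfrak a$ is the coordinate ring of $Z$, so
$$f_E(A-t)=f_E(0)-f_E(t)\asymp t^c.$$

In particular the supremum of $j/k$ on $R$ is $A$, and it is attained by a generator. We can therefore repeat the argument with the nonnegative weight $kA-j$. The part of weight zero is now $\bigoplus_kW_k(v)$, so $f_E(A-t)\asymp t^{d-\kappa}$. Comparing exponents gives $\kappa=d-c$.
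\end{proof}

\subsection{Valuations on products}

We first lift valuations from the quotient.

\begin{lemma}\label{lift}
Let $Y=X\git H$ be free in codimension one and let $v=\ord_E$ be a valuation on $Y$. There is an $H$-invariant divisorial valuation $w$ on $X$ with $A(w)=A(v)$ and $w(s)=v(s)$ for all invariant sections $s$. Its center meets $X^{ss}$ and dominates the center of $v$.
\end{lemma}

\begin{proof}
Let $\cO_v$ be the valuation ring. Let $B$ be the coordinate ring of the affine scheme $X^{ss}\times_Y\Spec\cO_v$, modulo its $\cO_v$-torsion. As $H$ is reductive, $B^H=\cO_v$, so a uniformizer is not invertible in $B$. Thus $B$ is faithfully flat and of finite type over $\cO_v$, and has a quasi-section. Spreading it out, we find a smooth variety $Y_1$, dominant and generically finite over $Y$, a prime divisor $E_1\subset Y_1$ with $\ord_{E_1}|_{\C(Y)}=ev$ for some $e\geq1$, and a morphism $x\colon Y_1\to X^{ss}$ over $Y$.

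The map $\psi\colon H\times Y_1\to X^{ss}$, $(h,y)\mapsto hx(y)$, is dominant and generically finite. Let $w$ be the restriction of $\frac1e\ord_{H\times E_1}$ to $\C(X)$. All the assertions except the one on log discrepancies are immediate.

For a rational $m$-canonical form $\eta$, put $a_\eta(b\ord_D)=b(1+\frac1m\ord_D\eta)$. By the ramification formula, this number is preserved by finite extensions of function fields. It equals the log discrepancy when $\eta$ generates $mK$ at the generic point of the center. Choose an invariant section $s$ of $-mK_X$ that does not vanish on the center of $v$. Then $s^{-1}$ defines such generators $\eta_Y$ for $v$ and $\eta_X$ for $w$. The form $\psi^*\eta_X$ is the product of the pullback of $\eta_Y$ and the $m$-th power of an invariant volume form on $H$. Hence $A(w)=a_{\eta_X}(w)=a_{\eta_Y}(v)=A(v)$.
\end{proof}

Next we need a relative form of \eqref{lc}.

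\begin{lemma}\label{content}
Let $X_1$ be a smooth variety and $X_2$ a complete flag manifold. Let $w$ be a divisorial or trivial valuation with center on $X_1\times X_2$, and let $w_1$ be its restriction to $\C(X_1)$. Let $s=\sum s_i\otimes e_i\neq0$, where $s_i\in\C(X_1)$ and $(e_i)$ is a basis of $H^0(X_2,kL)$. Then
$$w(s)\leq\min_iw_1(s_i)+k\big(A(w)-A(w_1)\big).$$
Moreover, $A(w)>A(w_1)$ unless the center of $w$ has the form $Z_1\times X_2$.
\end{lemma}

\begin{proof}
We may assume $k>0$. If $w_1$ is trivial, the pair $(X_1\times X_2,\frac1k\operatorname{div}s)$ is log canonical over the generic point of $X_1$ by \eqref{lc}, and both assertions follow.

Otherwise $w_1=b\ord_{E_1}$ for a smooth divisor $E_1$ on a smooth birational model $\widetilde X_1$. Then $A(w)-A(w_1)$ is the log discrepancy of $w$ for the pair $(\widetilde X_1\times X_2,E_1\times X_2)$. It is positive unless $w$ is a multiple of $\ord_{E_1\times X_2}$, which proves the last assertion.

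Multiply $s$ by a power of a local equation of $E_1$, so that $\min w_1(s_i)=0$. Then $s$ is nonzero on the general fiber over $E_1$. By \eqref{lc} and inversion of adjunction \cite{Kaw}, the pair with boundary $E_1\times X_2+\frac1k\operatorname{div}s$ is log canonical over the generic point of $E_1$. This is the required inequality.
\end{proof}

The permutations of the sides enter through the next proposition. For $I\subset\{1,\dots,n\}$ we write $X_I=\cB^I$, and $w_I$ for the restriction to $X_I$ of a valuation $w$ on $\cB^n$.

\begin{prop}\label{symmetric}
Let $w$ be a $G$-invariant divisorial valuation on $\cB^n$. Suppose that, for some $k>0$, the space $W_k(w)$ contains a nonzero section $s$ together with all its images under permutations of the factors. Then $w_I$ is trivial for every proper subset $I$.
\end{prop}

\begin{proof}
Suppose not, and take a minimal $I$ with $w_I$ nontrivial. Then $I$ is proper, and $|I|\geq2$ because $G$ is transitive on $\cB$. Choose $a\in I$ and $b\notin I$, and put $J=I\setminus\{a\}$. The valuations $w_J$ and $w_{\{a\}}$ are trivial. So the center $Z$ of $w_I$ is a proper subvariety of $X_J\times\cB$ that dominates both factors.

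The flag manifold $X_J$ has one $\P^1$-bundle $q\colon X_J\to Q$ for each simple root, and any two points of $X_J$ are joined by a chain of fibers of these bundles. We can therefore choose $q$ such that $Z$ is not a union of fibers of $q\times\mathrm{id}$. Trivialize $q$ over an open subset of $Q$, and let $u$ be the restriction of $w_I$ to $Q\times\cB$. By Lemma \ref{content},
$$\varepsilon=A(w_I)-A(u)>0.$$

Put $V=H^0(\cB,kL)$, and let $\P^1_{\C(Q)}$ be the generic fiber of $q$. Since $w_J$ is trivial,
$$\{\tau\in\C(X_J)\otimes V\mid w_I(\tau)\geq kA(w_I)\}$$
is a vector space over $\C(X_J)$. It is the generic fiber of a subbundle $\cN\subset V\otimes\cO$ on $\P^1_{\C(Q)}$.

Let $\tau$ be a nonzero section of $\cN(e)$. It is a binary form of degree $e$ with coefficients $\tau_i\in\C(Q)\otimes V$. Apply Lemma \ref{content} first with $X_2=\P^1$, and then with $X_2=\cB$, noting that $u$ is trivial on $\C(Q)$. This gives
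$$kA(w_I)\leq w_I(\tau)\leq\min_iu(\tau_i)+e\varepsilon\leq kA(u)+e\varepsilon.$$
Hence $e\geq k$. So $\cN$ is a direct sum of line bundles of degree at most $-k$.

The bundle $L$ has degree one on the fibers of $q$. Thus $s$ restricts on $\P^1_{\C(Q)}$ to a nonzero section of $\cO(k)\otimes V\otimes V\otimes V''$. Here the two copies of $V$ belong to the factors $a$ and $b$, and $V''$ belongs to the factors outside $I\cup\{b\}$. Apply Lemma \ref{content} with $X_1=X_I$. Since $w(s)\geq kA(w)$, every coefficient $s_i\in H^0(X_I,kL)$ of $s$ satisfies $w_I(s_i)\geq kA(w_I)$. So $s$ is a section of $\cO(k)\otimes\cN\otimes V\otimes V''$.

The same argument applies to the section obtained from $s$ by exchanging $a$ and $b$. It shows that $s$ is also a section of $\cO(k)\otimes V\otimes\cN\otimes V''$. Therefore $s$ is a section of
$$\cO(k)\otimes\cN\otimes\cN\otimes V''.$$
This is a sum of line bundles of degree at most $-k$, a contradiction.
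\end{proof}

\subsection{Proof of Theorem \ref{stable}}

Let $X=\cB^n$ and $Y=M_n(G)$. By Proposition \ref{aut} and Theorem \ref{semistable}, $Y$ is K-semistable with finite automorphism group. By Theorem \ref{known}, it suffices to rule out a dreamy divisor $E$, invariant under the symmetric group $S_n$, with $S(E)=A(E)$.

Suppose that $E$ exists. Let $v=\ord_E$, let $c\geq1$ be the codimension of its center, and let $w$ be the lift given by Lemma \ref{lift}. By Lemma \ref{ends}, for suitable $k$ the nonzero space $W_k(v)\subset W_k(w)$ defines a $G$-invariant rational map $\phi$ on $X$ of rank $\dim Y-c$. At a general point $x=(x_1,\dots,x_n)$ we therefore have
\begin{equation}\label{kernel}
\dim\ker d_x\phi=\dim G+c.
\end{equation}

The space $W_k(v)$ is invariant under $S_n$. By Proposition \ref{symmetric}, the center $Z$ of $w$ dominates every product of $n-1$ factors. By Proposition \ref{generic} it meets $X^\circ$. Since $Z$ is $G$-invariant and dominates the center of $v$, it has codimension $c$ in $X$.

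Write $w$ as a multiple of $\ord_D$, with $D$ a prime divisor on a resolution $\widetilde X\to X$. Fix an index $a$ and a general point $y$ of the product of the other $n-1$ factors. By generic smoothness, the fiber $\widetilde X_y$ is a smooth birational model of $\cB$, and $D$ cuts on it a nonempty reduced divisor. A component $D_y$ of this divisor has $A(D_y)=A(D)$, and its center has codimension $c$ in $\cB$. Sections in $W_k(w)$ restrict to sections in $W_k(\ord_{D_y})$.

By the first part of Lemma \ref{ends}, applied to $\cB$, the restriction of $\phi$ to $\{y\}\times\cB$ has rank at most $\dim\cB-c$. Consequently, for general $x$ and each $a$, the kernel of $d_x\phi$ contains a subspace $U_a\subset T_{x_a}\cB$ of dimension $c$.

The kernel also contains the tangent space $\g\cdot x$ of the orbit. The sum $\g\cdot x+U_1+U_2$ is direct, because no nonzero element of $\g$ fixes the three general flags $x_3,x_4,x_5$. So $\dim\ker d_x\phi\geq\dim G+2c$. This contradicts \eqref{kernel}.\qed

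\section{K\"ahler--Einstein Polygon Spaces}\label{classification}

\subsection{Polygons in $\R^3$}

A set $I\subset\{1,\dots,n\}$ is \emph{short} if $\sum_Ir_i<\sum_{I^c}r_i$, and \emph{long} if $I^c$ is short. The vector $r$ is \emph{generic} if every set is short or long. In that case $M(r)=U(r)/PGL_2$, where $U(r)\subset(\P^1)^n$ consists of the tuples in which every set of coinciding points is short \cite{Kl,KM}. The action on $U(r)$ is free.

\begin{theorem}\label{list}
Let $n\geq5$, and let $r$ be generic with $M(r)\neq\emptyset$. Then $M(r)$ admits a K\"ahler--Einstein metric if and only if it is isomorphic to one of the following:
\begin{enumerate}
\item $\P^{n-3}$ or $(\P^1)^{n-3}$;
\item the toric manifold $M(1,\dots,1,n,n)$, with $n$ odd;
\item the equilateral space $M(1,\dots,1)$, with $n$ odd.
\end{enumerate}
\end{theorem}

\begin{proof}
The manifolds in (1) are homogeneous, and (3) is covered by Theorem \ref{stable}. Case (2) is treated below. Conversely, $M(r)$ is rational, so it is Fano if it is K\"ahler--Einstein. Assume from now on that it is Fano. Any two long sets meet. So either there is no long pair, or the long pairs form a triangle, or they all share an index.

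If there is no long pair, the complement of $U(r)$ has codimension at least two. Then $M(r)$ and $M(1,\dots,1)$ have the same anticanonical ring, so they are isomorphic. The latter is singular for even $n\geq6$, so $n$ is odd.

If the long pairs form a triangle, $U(r)$ is defined by requiring three of the points to be distinct. Then $M(r)\simeq(\P^1)^{n-3}$.

In the remaining case we may assume that the long pairs are $\{1,n\},\dots,\{j,n\}$. Put $m=n-1-j$, and normalize $x_n=\infty$ and $x_1=0$. Then $M(r)$ is the quotient by $\C^*$ of an open subset of $\C^{j-1}\times(\P^1)^m$ whose complement has codimension at least two. Computing invariant anticanonical sections shows that $M(r)$ is the toric Fano variety with polytope
$$\Delta=\Big\{(y,u)\in[-1,\infty)^{j-1}\times[-1,1]^m\ \Big|\ \sum y_i+\sum u_i=0\Big\}.$$
It is K\"ahler--Einstein if and only if the barycenter of $\Delta$ is the origin \cite{WZ}.

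If $m=0$ we obtain $\P^{n-3}$. If $j=1$, then $\Delta$ is centrally symmetric. It is not simple for even $n\geq6$. For odd $n$ its toric variety is the anticanonical quotient of $(\P^1)^{n-2}$ by $\C^*$, whose stable points are the tuples with fewer than half of their entries at $0$ and fewer than half at $\infty$. This quotient is $M(1,\dots,1,n,n)$, which is therefore K\"ahler--Einstein.

Finally let $j\geq2$ and $m\geq1$. Projection to the cube $[-1,1]^m$ sends Lebesgue measure on $\Delta$ to a density proportional to $(j-1-\sum u_i)^{j-2}$ on the set $\sum u_i<j-1$, and zero elsewhere. This is a nonincreasing function of $\sum u_i$. It is constant on the cube only if $(j,m)=(2,1)$, that is, $n=4$. So $\sum u_i$ has negative mean on $\Delta$, and the barycenter is not the origin.
\end{proof}

\subsection{Polygons in $S^3$}

Let $n=2g+1\geq5$. Closed $n$-gons in $S^3=SU(2)$ with sides of length $\pi/2$ correspond to representations of the fundamental group of the $n$-punctured sphere with traceless local monodromy. A choice of distinct punctures $z_1,\dots,z_n\in\C$ makes their moduli space a Fano manifold $N(z)$ of dimension $n-3$, the moduli space of rank two parabolic bundles with weights $(0,\frac12)$. By Casagrande's theorem \cite{Ca}, $N(z)$ is the variety of $(g-1)$-dimensional subspaces $\Pi\subset\C^n$ on which both $\sum x_i^2$ and $\sum z_ix_i^2$ vanish.

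These manifolds are not covered by Theorem \ref{semistable}. We use instead a result of Koll\'ar and Zhuang \cite[Section 3]{KZ}: \emph{an abelian $2$-group acting on a smooth complex projective scheme $Z$ of pure dimension $e$, with $\chi(\cO_Z)$ odd, has an orbit of size at most $2^e$.}

\begin{theorem}\label{spherical}
For every odd $n\geq5$ and all distinct $z_1,\dots,z_n$, the manifold $N(z)$ admits a K\"ahler--Einstein metric.
\end{theorem}

\begin{proof}
The group $\Gamma\simeq(\Z/2)^{n-1}$ of sign changes modulo $\pm1$ acts on $N=N(z)$. The sign changes that preserve a given $\Pi$ split $\C^n$ into joint eigenspaces, of dimensions $n_1,\dots,n_b$ say, and $\Pi$ splits accordingly. A common isotropic subspace of the $i$-th eigenspace has dimension at most $(n_i-1)/2$, since one of dimension $n_i/2$ would make the discriminant of the restricted pencil a square. Thus $(n-3)/2\leq(n-b)/2$, so $b\leq3$. The stabilizer of $\Pi$ in $\Gamma$ therefore has order at most $4$, and every orbit has at least $2^{n-3}$ points.

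By Tian's criterion \cite{T87} it suffices to show that the equivariant alpha invariant $\alpha_\Gamma(N)$ is at least $1$. Otherwise there is a $\Gamma$-invariant effective divisor $D\sim_\Q-\lambda K_N$, with $\lambda<1$, such that $(N,D)$ is log canonical but not klt. Let $Z$ be the union of the $\Gamma$-translates of a minimal log canonical center. Its components are disjoint and have rational singularities \cite{Ka}.

As $-(K_N+D)$ is ample, the ideal sheaf of $Z$ has no higher cohomology \cite[Theorem 11.1]{Fn}. It has no global sections either, so $\chi(\cO_Z)=\chi(\cO_N)=1$. Apply the result of Koll\'ar and Zhuang to an equivariant resolution of $Z$. We obtain an orbit in $N$ of size at most $2^{\dim Z}<2^{n-3}$, a contradiction.
\end{proof}

\end{document}
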